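\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\ind}{\mathbf 1_{\mathcal F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\im}{Im}

\title{How fast do random $2\times2$ matrix products grow?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to an absolute multiplicative constant, the gap between the Lyapunov exponents of every i.i.d.\ product of invertible $2\times2$ matrices with finite logarithmic moments. The gap is comparable to the infimum, over all geodesic segments of hyperbolic space, of an explicit one-step quantity: the mean displacement of the segment, plus its mean square displacement normalized by its length. No stationary measure enters the formula, and the constant does not depend on the law.

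As a consequence, the growth rate of $F_{n+2}=a_nF_{n+1}+F_n$, with arbitrary real i.i.d.\ coefficients, is always of the order of
$$\bigl|\EE\log(1+ia_1)\bigr|.$$
We obtain a similar formula for the one-dimensional Anderson model, uniform in the energy and in the law of the potential. We also find the order of the growth rate of $F_{n+2}=\lambda F_{n+1}\pm F_n$, uniformly in $\lambda$ and in the bias of the signs.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with random recurrences $F_{n+2}=a_nF_{n+1}+b_nF_n$, and more generally with products of independent copies of a random matrix $M\in GL_2(\mathbb C)$ such that $\log\|M\|$ and $\log\|M^{-1}\|$ are integrable. The two Lyapunov exponents $\gamma\ge\gamma'$ have sum $\EE\log|\det M|$, so the only unknown is the gap
$$\ell:=\gamma-\gamma'.$$
When $|\det M|=1$, we have $\ell=2\gamma$.

Furstenberg's theorem \cite{Fu} gives a qualitative condition for $\ell>0$. The evaluation of $\ell$, a problem emphasized by Kingman \cite{Ki}, normally requires a stationary measure which is not known. Viswanath \cite{Vi} found this measure for $F_{n+2}=F_{n+1}\pm F_n$ with fair signs. Janvresse, Rittaud and de la Rue \cite{JRR} treated biased signs and raised the case of $F_{n+2}=\lambda F_{n+1}\pm F_n$. They solved it in \cite{JRR2} for $\lambda=2\cos(\pi/k)$ and $\lambda\ge2$, where the matrices generate a discrete group. In general the exponent appears to be a fractal function of the parameters \cite{ET}, and one does not expect an exact formula.

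Two other kinds of results are available. The first consists of asymptotics along particular degenerating families, for instance at the band edge of the Anderson model \cite{DG}, near the identity \cite{CLTT}, or near balanced diagonal matrices \cite{GG,DSS}. The second consists of effective lower bounds. These have been derived from entropy (see \cite{Le}), from unitary representations \cite{SVW,AS}, and from the smoothness of the law \cite{Dr}. Fujiwara and Tanaka \cite{FT} recently studied uniform lower bounds for the drift in Gromov hyperbolic spaces, in relation with the joint minimal displacement. To our knowledge, none of these works gives matching upper and lower bounds for all laws.

Our aim is to provide such bounds. We assume neither irreducibility, nor discreteness, nor regularity of the law, and the constants are absolute.

\subsection{Results}

We write $A\lesssim B$ or $A=O(B)$ when $|A|\le CB$ with an absolute constant $C$, and $A\asymp B$ when $A\lesssim B\lesssim A$.

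Let $X$ be the hyperbolic space $\HH^3$ of curvature $-1$. For real matrices one may take $X=\HH^2$ instead. The matrix $M$ acts on $X$ by an isometry $g$, and $d(o,go)=\log(\|M\|^2/|\det M|)$ for the standard base point $o$. Hence, if $g_1,g_2,\dots$ are independent copies of $g$,
$$\ell=\lim_{n\to\infty}\frac1n\,\EE\, d(o,g_1\cdots g_no).$$

A \emph{segment} is a pair $s=(x,y)$ of points of $X$, possibly equal. Its length is $L:=d(x,y)$. Label the two points $gx,gy$ as $x',y'$ in the order which minimizes
$$\Delta:=d(x,x')+d(y,y'),$$
with $x'=gx$ in case of a tie. The displacements of the two ends are the random tangent vectors $u:=\exp_x^{-1}x'$ and $v:=\exp_y^{-1}y'$. We set
\begin{equation}\label{Lambda}
\Lambda(s):=|\EE u|+|\EE v|+\EE\,\frac{\Delta^2}{1+L+\Delta}\,.
\end{equation}

\begin{theo}\label{main}
There is an absolute constant $C$ such that, for every random isometry $g$ of $X$ with $\EE\,d(o,go)<\infty$,
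$$C^{-1}\inf_s\Lambda(s)\ \le\ \ell\ \le\ C\inf_s\Lambda(s).$$
\end{theo}

The order of magnitude of $\ell$ is thus given by one step of the product and a minimization over at most six real parameters. For the classical recurrences, this minimization can be reduced to one parameter or to none.

\begin{theo}\label{coeff}
Let $(a_n)$ be independent copies of a real random variable $a$ with $\EE\log(1+|a|)<\infty$. Below, $\gamma$ is the upper Lyapunov exponent of the recurrence and $\log$ is the principal branch.
\begin{itemize}
\item {\bf Fibonacci case:} For $F_{n+2}=a_nF_{n+1}+F_n$,
$$\gamma\asymp\bigl|\EE\log(1+ia)\bigr|.$$
\item {\bf Anderson case:} For $F_{n+2}=a_nF_{n+1}-F_n$,
$$\gamma\asymp\inf_{0<k<\pi}\left|\EE\log\Bigl(1+i\,\frac{a-2\cos k}{2\sin k}\Bigr)\right|.$$
\end{itemize}
\end{theo}

In the Anderson case, $a$ is the energy minus the potential, and $1/\gamma$ is the localization length. Up to conjugation, the expression inside the logarithm is the inverse transmission amplitude of one impurity in a perfect chain at wave number $k$. The random phase approximation \cite{ATAF} replaces $\gamma$ by the real part of the expectation. (See \cite{KS} for rigorous upper bounds in terms of scattering data.) Theorem~\ref{coeff} says that this approximation always has the right order, once the mean phase shift is included and $k$ is optimized. For instance, with a small centered bounded noise of size $\varsigma$, the same formula gives the order $\varsigma^2$ inside the band and the order $\varsigma^{2/3}$ of \cite{DG} at its edge.

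\begin{theo}\label{signs}
Let $\gamma_{p,\lambda}$ be the upper Lyapunov exponent of $F_{n+2}=\lambda F_{n+1}\pm F_n$, where the signs are independent, $+$ has probability $p\in(0,1)$ and $-$ has probability $q=1-p$.
\begin{itemize}
\item {\bf Case $0<\lambda\le1$:}
$$\gamma_{p,\lambda}\asymp\frac{p\lambda^2}{\lambda+q\log(2/q)}\,.$$
\item {\bf Case $\lambda\ge1$:}
$$\gamma_{p,\lambda}\asymp p\log\Bigl(2+\frac1{p+|\lambda-2|}\Bigr)+\arcosh\max(1,\lambda/2).$$
\end{itemize}
\end{theo}

The factor $\log(2/q)$ comes from long segments. It shows that Theorem~\ref{main} becomes false if only points are used (Remark~\ref{points}).

Section~\ref{geom} contains the geometric estimates. The two inequalities of Theorem~\ref{main} are proved in Sections~\ref{upper} and~\ref{lower}, and the recurrences are treated in Section~\ref{rec}.

\section{Displacement of segments}\label{geom}

We use the following standard facts (see \cite{BH}). The distance is convex on $X\times X$, and each map $\exp_x^{-1}$ is $1$-Lipschitz. Any four points satisfy
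\begin{equation}\label{four}
d(x,y)+d(z,z')\le\max\bigl\{d(x,z)+d(y,z'),\ d(x,z')+d(y,z)\bigr\}+O(1).
\end{equation}
For $r\ge0$, put $\rho(r):=\min(r,r^2)$ and $\rho_L(r):=r^2/(1+L+r)$. The function $\rho_L$ is increasing and convex, and
\begin{equation}\label{rho}
\rho_L\le\rho\le(2+L)\rho_L,\qquad \rho_L(r+r')\le4\rho_L(r)+4\rho_L(r').
\end{equation}

\subsection{A smooth version of the distance}

For $z\in X$, let $b_z(x):=\log\cosh d(x,z)$. This function differs from $d(x,z)$ by at most $\log2$, and its gradient $\xi=\nabla b_z(x)$ has norm $\tanh d(x,z)<1$. If $u=r\omega$, where $\omega$ is a unit tangent vector at $x$, the law of cosines gives
\begin{equation}\label{cos}
b_z(\exp_xu)-b_z(x)=\log\bigl(\cosh r+\ps\xi\omega\sinh r\bigr)=\ps\xi u+\Phi(u,\xi).
\end{equation}
The second equality defines $\Phi(u,\xi)$ for all $|\xi|\le1$. In particular $\Hess b_z=I-\xi\otimes\xi$, so the derivatives of $b_z$ of orders one to three are uniformly bounded.

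\begin{lemma}\label{Phi}
Let $|\xi|,|\xi'|\le1$, $u=r\omega$ and $c=\ps\xi\omega$. Then
$$\tfrac1{15}(1-c^2)\rho(r)\le\Phi(u,\xi)\le\min\bigl\{2\rho(r),\,(1-c^2)e^{2r}\bigr\},\qquad
|\Phi(u,\xi)-\Phi(u,\xi')|\lesssim|\xi-\xi'|\,r^2e^{2r}.$$
\end{lemma}

\begin{proof}
As a function of $r$, $\Phi$ vanishes at $0$ together with its derivative, and $\Phi\le2r$. Its second derivative $(1-c^2)/(\cosh r+c\sinh r)^2$ lies between $(1-c^2)e^{-2r}$ and $\min\{1,(1-c^2)e^{2r}\}$. This gives the upper bounds, and the lower bound for $r\le1$. The lower bound for $r\ge1$ follows by convexity. Finally, $\partial_c\Phi=\sinh r/(\cosh r+c\sinh r)-r=O(r^2e^{2r})$.
\end{proof}

\subsection{Long segments}\label{longseg}

We call a segment \emph{long} if $L\ge L_0$, where $L_0$ is a sufficiently large absolute constant. The implied constants in the estimates on long segments do not depend on $L_0$.

Fix a long segment $(x,y)$. Let $\sigma$ be the unit speed geodesic with $\sigma(-L/2)=x$ and $\sigma(L/2)=y$. Let $e_x:=-\dot\sigma(-L/2)$ and $e_y:=\dot\sigma(L/2)$ be the outward unit vectors.

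Consider any pair $(x',y')$ with $d(x',y')=L$. Define $\sigma'$ in the same way, and $u,v,\Delta$ as in the introduction, without requiring the labelling to be minimal. Put
$$\tau:=\tfrac12\bigl(d(x,y')-d(x',y)\bigr),\qquad W:=-\ps{e_x}u-\ps{e_y}v,\qquad\delta:=e^{-L/10}.$$
Informally, $\tau$ measures how far the segment slides along $\sigma$, and $W$ how far its ends leave $\sigma$. We have $|\tau|\le\Delta$, and $0\le W\le\Delta$ by convexity of the distance. We say that $(x',y')$ is \emph{near} if $\Delta\le L/100$, and \emph{far} otherwise. Then
\begin{equation}\label{nearfar}
\delta\Delta^2\lesssim L\delta\,\rho_L(\Delta)\lesssim\rho_L(\Delta)\quad\text{(near pairs)},\qquad
\Delta\lesssim\rho_L(\Delta)\quad\text{(far pairs)}.
\end{equation}

\begin{lemma}\label{parallel}
For a near pair,
\begin{equation}\label{ends}
\ps{e_x}u+\Phi(u,e_x)=-\tau+O(\delta\Delta^2),\qquad\ps{e_y}v+\Phi(v,e_y)=\tau+O(\delta\Delta^2).
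\end{equation}
Moreover, if $|t|\le L/3$ and $|t+a|\le L/3$, then
\begin{equation}\label{inner}
\exp_{\sigma(t)}^{-1}\sigma'(t+a)=(\tau+a)\,\dot\sigma(t)+J_t(u,v)+O\bigl(\delta(\Delta^2+a^2)\bigr),
\end{equation}
where $J_t$ is a linear map of norm $O(\delta)$ which depends only on $x$, $y$ and $t$.
\end{lemma}

\begin{proof}
We use the hyperboloid model. Every point can be written $\zeta=\sqrt{1+|w|^2}\,\sigma(h)+w$, with $w$ orthogonal to the plane spanned by $\sigma$, and then
\begin{equation}\label{fermi}
\cosh d(\zeta,\sigma(t))=\sqrt{1+|w|^2}\,\cosh(h-t).
\end{equation}
Let $h(t),w(t)$ be these coordinates for
$$\sigma'(t)=\frac{\sinh(L/2-t)\,x'+\sinh(L/2+t)\,y'}{\sinh L}\,.$$
Define $J_t(u,v)$ by the same expression, with $x',y'$ replaced by the components $u^\perp,v^\perp$ of $u,v$ normal to $\sigma$. The $w$-coordinate of $x'$ is $u^\perp\sinh|u|/|u|$, and likewise for $y'$. For $|t|\le L/3$, the two coefficients above and their derivatives are $O(e^{-L/6})$. Since $e^\Delta\le e^{L/100}$, we get
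\begin{equation}\label{wt}
|w(t)|+|\dot w(t)|\lesssim\delta\Delta,\qquad w(t)=J_t(u,v)+O(\delta\Delta^2).
\end{equation}

Take $\zeta=\sigma'(t)$ with $|t|\le L/3$. Its distances to $x$ and $y$ lie between $L/7$ and $6L/7$. By \eqref{fermi}, $|h(t)|<L/2$ and $d(x,\zeta)=L/2+h(t)+O(|w(t)|^2)$. The angle $\vartheta$ subtended at $\zeta$ by $x$ and $x'$ is $O(\sinh\Delta/\sinh(L/6))=O(\delta\Delta)$. The law of cosines in the triangle $x\zeta y'$ gives $d(x,y')=d(x,\zeta)+d(\zeta,y')+O(\vartheta^2)$. The same argument applies at the other end. Therefore
$$d(x,y')=L+h(t)-t+O(\delta\Delta^2),\qquad d(x',y)=L-h(t)+t+O(\delta\Delta^2).$$
It follows that
\begin{equation}\label{ht}
h(t)=t+\tau+O(\delta\Delta^2),\qquad d(x',y)-L=-\tau+O(\delta\Delta^2).
\end{equation}
By Taylor's formula for $\log\cosh$,
$$b_y(x')-b_y(x)=(d(x',y)-L)\tanh L+O(e^{-L}\Delta^2).$$
Compare this with \eqref{cos}, where $\xi=(\tanh L)e_x$, and use Lemma~\ref{Phi}. This gives the first half of \eqref{ends}. The second half is symmetric.

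Now let $\zeta$ have coordinates $h,w$ with $|w|\le1$. Put $k=h-t$ and $r=d(\zeta,\sigma(t))$. Then
$$\exp^{-1}_{\sigma(t)}\zeta=\frac r{\sinh r}\Bigl(\sqrt{1+|w|^2}\,\sinh k\ \dot\sigma(t)+w\Bigr).$$
The function $\log(r/\sinh r)$ is a Lipschitz function of $\log\cosh r$. Hence \eqref{fermi} gives $r/\sinh r=(1+O(|w|^2))\,k/\sinh k$, and
$$\exp^{-1}_{\sigma(t)}\zeta=k\dot\sigma(t)+w+O\bigl(|w|(|w|+|k|)\bigr).$$
Taking $\zeta=\sigma'(t+a)$ and using \eqref{wt} and \eqref{ht}, we obtain \eqref{inner}.
\end{proof}

Adding the two equations \eqref{ends}, we find for near pairs
\begin{equation}\label{W}
W=\Phi(u,e_x)+\Phi(v,e_y)+O(\delta\Delta^2).
\end{equation}
Since $0\le\Phi\le2\rho$, the estimates \eqref{nearfar}, \eqref{ends} and \eqref{W} show that all pairs, near or far, satisfy
\begin{equation}\label{all}
\ps{e_x}u=-\tau+O(W+\rho_L(\Delta)),\qquad\ps{e_y}v=\tau+O(W+\rho_L(\Delta)),\qquad W\lesssim\rho(\Delta).
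\end{equation}

\begin{lemma}\label{aligned}
If $b_z(y)-b_z(x)\le t$, then $|\nabla b_z(x)-e_x|^2\le2e^t/\sinh L$. If this holds with $t=L/2$, every near pair satisfies $\Phi(u,\nabla b_z(x))=\Phi(u,e_x)+O(\delta\Delta^2)$.
\end{lemma}

\begin{proof}
Let $c=\ps{\nabla b_z(x)}{e_x}$. By \eqref{cos}, $e^t\ge\cosh L-c\sinh L\ge(1-c)\sinh L$. Moreover $|\nabla b_z(x)-e_x|^2\le2(1-c)$. The last assertion follows from Lemma~\ref{Phi}, because $e^{-L/4}e^{L/50}\le\delta$.
\end{proof}

\section{The upper bound}\label{upper}

\begin{prop}\label{up}
For every segment $s$, we have $\ell\lesssim\Lambda(s)$. This remains true if $\Lambda(s)$ is computed with any measurable rule for labelling $gx,gy$ as $x',y'$.
\end{prop}

\begin{proof}
If $s$ is long, let $f$ be the even function with $f(t)=t^2/(2L)$ for $|t|\le L/2$ and $f(t)=|t|/2-L/8$ otherwise. If $s$ is not long, let $f=0$. On segments of length $L$, define
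$$V_z(x,y):=\tfrac12\bigl(b_z(x)+b_z(y)\bigr)+f\bigl(b_z(x)-b_z(y)\bigr).$$
This is symmetric in $x$ and $y$. We claim that
\begin{equation}\label{onestep}
\EE\,V_z(gs)\le V_z(s)+O(\Lambda(s))\qquad\text{for all }z\in X.
\end{equation}
If $s$ is not long, this follows from \eqref{cos}, from $\Phi\le2\rho$ and from \eqref{rho}.

Let $s$ be long. We have $f(t+a)-f(t)-f'(t)a\le\min\{a^2/(2L),|a|\}\lesssim\rho_L(|a|)$. Thus
$$V_z(gs)-V_z(s)\le\alpha\bigl(b_z(x')-b_z(x)\bigr)+(1-\alpha)\bigl(b_z(y')-b_z(y)\bigr)+O(\rho_L(\Delta)),$$
where $\alpha:=\frac12+f'(b_z(x)-b_z(y))\in[0,1]$ is not random. If $\alpha>0$, then $b_z(y)-b_z(x)<L/2$. In that case
$$b_z(x')-b_z(x)\le\ps{\nabla b_z(x)}u+W+O(\rho_L(\Delta)).$$
For near pairs this comes from Lemma~\ref{aligned} and \eqref{W}, and for far pairs all the terms are $O(\Delta)$. Since $\EE W\le|\EE u|+|\EE v|$, the expectation of the right-hand side is $O(\Lambda(s))$. The term in $y$ is treated in the same way when $\alpha<1$. This proves \eqref{onestep}.

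Apply \eqref{onestep} with $z=(g_1\cdots g_{n-1})^{-1}o$. By induction, $\EE V_o(g_1\cdots g_ns)\le V_o(s)+O(n\Lambda(s))$. Since $V_o(hs)-d(o,ho)$ is bounded over all isometries $h$, the result follows.
\end{proof}

\section{The lower bound}\label{lower}

Fix $\eps>\ell$. We are going to construct a segment $s$ with $\Lambda(s)\lesssim\eps$.

\subsection{An almost stationary potential}

Furstenberg's formula expresses $\ell$ as the mean increment of the Busemann functions averaged over a stationary measure. To avoid any assumption on the law, we use a finite-time version of this average.

Choose $n\ge2/\eps$ such that $\EE\,d(o,g_1\cdots g_no)\le n\eps$. Let $\eta$ be the average of the laws of $g_1\cdots g_jo$ for $0\le j<n$. Set
$$B(x):=\int b_z(x)\,d\eta(z),\qquad\phi:=B\circ g^{-1}-B=\int b_z\,d(g\eta-\eta)(z).$$
The function $B$ is smooth, convex and $1$-Lipschitz, and $B-d(o,\cdot)$ is bounded. By telescoping, $\EE\phi=\frac1n\EE(b_{g_1\cdots g_no}-b_o)$. Therefore, at every point,
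\begin{equation}\label{mean}
|\EE\phi|\le\eps,\qquad|\EE\nabla\phi|\le\eps.
\end{equation}

The next lemma controls the fluctuations of $\phi$. It rests on the fact, due to Faraut and Harzallah \cite{FH}, that $\log\cosh d$ is a kernel of negative type. The link between such kernels and the escape of random walks is familiar from the theory of harmonic cocycles (see \cite{EO}).

\begin{lemma}\label{energy}
There is a random variable $\cE\ge0$ with $\EE\cE\le2\eps$ such that, for all $x,y\in X$,
$$|\nabla\phi(x)|^2+\tfrac12\|\Hess\phi(x)\|^2\le\cE,\qquad(\phi(x)-\phi(y))^2\le2\cE\,d(x,y).$$
\end{lemma}

\begin{proof}
On signed measures with total mass zero and finite first moment, consider the symmetric bilinear form $Q(m,m'):=-\iint b_z(z')\,dm(z)\,dm'(z')$. For any $x$, the law of cosines reads
$$b_z(z')=b_z(x)+b_{z'}(x)+\log\bigl(1-\ps{\nabla b_z(x)}{\nabla b_{z'}(x)}\bigr).$$
Expand the logarithm in a power series, which is dominated by $2d(x,z)$. We get
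$$Q(m,m)=\sum_{j\ge1}\frac1j\,\Bigl|\int\nabla b_z(x)^{\otimes j}\,dm(z)\Bigr|^2\ge0.$$
Let $m=g\eta-\eta$ and $\cE:=Q(m,m)$. The terms $j=1,2$ give the first inequality. The second is the Cauchy--Schwarz inequality for $Q$, applied to $m$ and to the difference of the Dirac masses at $x$ and $y$. Finally, since $g$ is an isometry, $\cE=2\int\phi\,d\eta$. Hence $\EE\cE\le2\eps$ by \eqref{mean}.
\end{proof}

Let $H_x$ be the Hessian of $B$ at $x$. For $u=r\omega$, put
$$R_x(u):=B(\exp_xu)-B(x)-\ps{\nabla B(x)}u=\int\Phi(u,\nabla b_z(x))\,d\eta(z).$$
By Lemma~\ref{Phi},
\begin{equation}\label{R}
\tfrac1{15}\,\rho(r)\ps{H_x\omega}\omega\le R_x(u)\le\min\bigl\{2r,\ e^{2r}\ps{H_x\omega}\omega\bigr\}.
\end{equation}
If $\Pi$ denotes parallel transport from $x'=\exp_xu$ to $x$, then
\begin{equation}\label{taylor}
\Pi\,\nabla(B\circ g^{-1})(x')=\nabla B(x)+H_xu+\nabla\phi(x)+O(\rho(r)+\cE).
\end{equation}
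For $r\le1$, this is Taylor's formula together with $\|\Hess\phi\|\le\sqrt{2\cE}$. For $r\ge1$, every term is $O(r)$.

\subsection{The case of a sharp minimum}

Put $\theta:=10^{-3}$, $r_0:=(L_0+3/\theta)/2$ and $\kappa:=e^{-2r_0}$. Let $x_0$ minimize $B$. This point is an analogue of the conformal barycenter of Douady and Earle \cite{DE}.

Suppose first that $H_{x_0}\ge\kappa I$, and let $u=\exp_{x_0}^{-1}(gx_0)$. Since $d(x_0,g^{-1}x_0)=|u|$, \eqref{R} gives $\phi(x_0)\ge\kappa\rho(|u|)/15$. Hence $\EE\rho(|u|)\lesssim\eps$. The gradient of $B\circ g^{-1}$ vanishes at $gx_0$, so taking expectations in \eqref{taylor} gives $H_{x_0}\EE u=O(\eps)$. Therefore $\Lambda((x_0,x_0))\lesssim\eps$, as required.

For the rest of this section, we assume that $\ps{H_{x_0}\omega}\omega<\kappa$ for some unit vector $\omega$.

\subsection{The case of a flat minimum: choice of a segment}

The function $B$ now has a long valley, and we look for a segment lying along its bottom. Let $s=(x,y)$ minimize the proper function
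$$\Psi(x,y):=B(x)+B(y)-\theta\,d(x,y)+\theta\,\frac{(B(x)-B(y))^2}{1+d(x,y)}\,.$$
The third term stretches the segment, and the last one keeps it from sliding.

By \eqref{R}, $B\le B(x_0)+1$ at the two points $\exp_{x_0}(\pm r_0\omega)$. Comparing $s$ with this pair, we get
$$2B(x_0)-\theta L\le\Psi(x,y)\le2B(x_0)+3-2\theta r_0.$$
Thus $L\ge L_0$, and we may use the notation of Section~\ref{longseg}. Put
$$T:=B(x)-B(y),\qquad\beta:=\frac{2\theta T}{1+L},\qquad\theta^*:=\theta+\frac{\theta T^2}{(1+L)^2}\,.$$
As $|T|\le L$, we have $|\beta|\le2\theta$ and $\theta\le\theta^*\le2\theta$. The first order conditions at the minimum are
\begin{equation}\label{critical}
\nabla B(x)=\theta_xe_x,\quad\nabla B(y)=\theta_ye_y,\qquad\text{where}\quad
\theta_x:=\frac{\theta^*}{1+\beta},\quad\theta_y:=\frac{\theta^*}{1-\beta}\,.
\end{equation}
Both numbers lie in $[\theta/2,3\theta]$. With $\Theta:=\theta_x+\theta_y$, we have $\theta_y-\theta_x=\beta\Theta$.

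These small slopes force $\eta$ to have mass at both ends of the segment. Let
$$Z_y:=\{z:\ \ps{\nabla b_z(y)}{e_y}\le1/2\},$$
and define $Z_x$ likewise. From $\theta_y\ge-\eta(Z_y)+\frac12(1-\eta(Z_y))$ we get $\eta(Z_y)\ge1/4$. For $z\in Z_y$, \eqref{cos} and Lemma~\ref{aligned} give
\begin{equation}\label{Z}
b_z(x)-b_z(y)\ge L-\log4,\qquad\nabla b_z(x)=e_x+O(e^{-L}).
\end{equation}
Integrating $\Hess b_z$ over $Z_y$, we deduce
\begin{equation}\label{hess}
H_x\ge\tfrac14(I-e_x\otimes e_x)-O(e^{-L}).
\end{equation}
The same statements hold with $x$ and $y$ exchanged.

The main point is that the minimum of $\Psi$ is stable. For a pair $(x',y')$ at distance $L$, write $R_x=R_x(u)$, $R_y=R_y(v)$, and
$$G:=\Psi(x',y')-\Psi(x,y)\ge0,\qquad S:=B(x')-B(y')-T.$$
Note that $G$ does not depend on the labelling of the pair. By \eqref{critical},
\begin{align}
G&=(1+\beta)\bigl(B(x')-B(x)\bigr)+(1-\beta)\bigl(B(y')-B(y)\bigr)+\frac{\theta S^2}{1+L}\label{G1}\\
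&=(1+\beta)R_x+(1-\beta)R_y-\theta^*W+\frac{\theta S^2}{1+L},\label{G2}\\
S&=\Theta\ps{e_x}u+\theta_yW+R_x-R_y.\label{S}
\end{align}

\begin{prop}\label{stable}
If the labelling of $(x',y')$ minimizes $\Delta$, then $\rho_L(\Delta)+R_x+R_y+W\lesssim G$.
\end{prop}

\begin{proof}
{\bf Step 1.} Suppose that, for some labelling and some $N\ge0$,
\begin{equation}\label{hyp}
W\le32(R_x+R_y)+N.
\end{equation}
Since $66\theta<1/2$, \eqref{G2} gives $R_x+R_y+W+S^2/(1+L)\lesssim G+N$. By \eqref{S} and \eqref{rho}, it follows that $\rho_L(|\ps{e_x}u|)\lesssim G+N$. Now either $|u|\le2|\ps{e_x}u|$, or $\rho(|u|)\lesssim R_x$ by \eqref{hess} and \eqref{R}. In both cases $\rho_L(|u|)\lesssim G+N$. The same holds for $v$, so that
\begin{equation}\label{concl}
\rho_L(\Delta)+R_x+R_y+W\lesssim G+N.
\end{equation}

{\bf Step 2.} Assume that the minimal labelling is near. Apply Lemma~\ref{aligned} to $z\in Z_y$ and integrate over $Z_y$. This gives $\Phi(u,e_x)\le4R_x+O(\delta\Delta^2)$, and similarly at $y$. By \eqref{W} and \eqref{nearfar}, \eqref{hyp} holds with $N\lesssim L\delta\rho_L(\Delta)$. For $L_0$ large, $N$ is absorbed by the left-hand side of \eqref{concl}, and we are done.

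{\bf Step 3.} Assume that both labellings are far. Let $z\in Z_y$ and $z'\in Z_x$. By \eqref{Z}, the sum $d(x,z)+d(y,z')$ exceeds $d(x,z')+d(y,z)$ by at least $2L-O(1)$. Two applications of \eqref{four} therefore give
$$d(x,z)+d(y,z')\le L+d(z,z')+O(1)\le d(x',z)+d(y',z')+O(1),$$
the second inequality being valid for at least one of the two labellings. Replace $d$ by $\log\cosh d$, and use \eqref{cos} and \eqref{Z}. We obtain
$$W\le\Phi(u,\nabla b_z(x))+\Phi(v,\nabla b_{z'}(y))+O(1+e^{-L}\Delta).$$
One labelling satisfies this on a set of pairs $(z,z')$ of $\eta\otimes\eta$-measure at least $1/32$. Averaging over that set, we get \eqref{hyp} for this labelling, with $N\lesssim1+e^{-L}\Delta\lesssim\rho_L(\Delta)/L$. Again $N$ is absorbed, and $\Delta\lesssim\rho_L(\Delta)\lesssim G$. The bound $\Delta\lesssim G$ then also holds for the minimal labelling. This suffices, because $\rho_L(\Delta)$, $R_x$, $R_y$ and $W$ are all $O(\Delta)$.
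\end{proof}

\subsection{Random displacement of the segment}

From now on, $u,v,\Delta,\tau$ refer to $gs$ with its minimal labelling. Let $\cF$ be the event that this labelling exchanges the ends, that is, $(x',y')=(gy,gx)$. For the pair $g^{-1}s$, the number $\Delta$ and the event $\cF$ are the same. Its sliding parameter $\check\tau$ equals $-\tau$ outside $\cF$, and $\tau$ on $\cF$.

Let $G$ and $S$ refer to $g^{-1}s$. We may compute $G$ from \eqref{G1} without exchanging the ends:
$$G=(1+\beta)\phi(x)+(1-\beta)\phi(y)+\theta\,\frac{(\phi(x)-\phi(y))^2}{1+L}\,.$$
By \eqref{mean} and Lemma~\ref{energy}, $\EE G\le3\eps$. Proposition~\ref{stable} and \eqref{rho} now yield
\begin{equation}\label{variance}
\EE\rho_L(\Delta)\lesssim\eps,\qquad\EE\rho(\Delta)\lesssim L\eps.
\end{equation}
It remains to control the mean displacement.

\begin{lemma}\label{slide}
Let $c_0:=T/\Theta$. Then $|\EE(\tau-2c_0\ind)|\lesssim\eps$ and $c_0^2\,\PP(\cF)\lesssim L\eps$.
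\end{lemma}

\begin{proof}
Give $g^{-1}s$ its minimal labelling. By \eqref{S}, \eqref{all} and Proposition~\ref{stable}, $S=-\Theta\check\tau+O(G)$. On the other hand, the definition of $S$ gives
$$S=\phi(x)-\phi(y)\quad\text{outside }\cF,\qquad S=-2T-\phi(x)+\phi(y)\quad\text{on }\cF.$$
In both cases
$$\phi(x)-\phi(y)=\Theta(\tau-2c_0\ind)+O(G),$$
and the first claim follows from \eqref{mean}. Since $|S|\le\min(\Delta,2L)$, we have $S^2\lesssim L\rho_L(\Delta)$. By Lemma~\ref{energy}, $T^2\ind\lesssim L(\rho_L(\Delta)+\cE)$, which gives the second claim.
\end{proof}

\begin{lemma}\label{crude}
We have $|\EE u|+|\EE v|\lesssim L^2\eps$.
\end{lemma}

\begin{proof}
Let $e'$ be the outward unit vector of $gs$ at $x'$. Applying $g$ to \eqref{critical}, we get
$$\nabla(B\circ g^{-1})(x')=(\theta_x+\beta\Theta\ind)\,e'.$$
The vector $e'$ is the gradient of $d$ in its first variable at $(x',y')$. The derivatives of $d$ of orders one to three are bounded on $\{d\ge1\}$, because $\cosh d$ is bilinear in the hyperboloid model. Hence
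$$\Pi e'=e_x+\frac{(\cosh L)\,u^\perp-v^\perp}{\sinh L}+O(\rho(\Delta)),$$
by Taylor's formula if $\Delta\le1$ and trivially otherwise. In particular $|\Pi e'-e_x|\lesssim\min(1,\Delta)$, so that $\beta\ind(\Pi e'-e_x)=O(\beta^2\ind+\rho(\Delta))$. By Lemma~\ref{slide}, $\beta^2\PP(\cF)\lesssim\eps$.

Write $\bar u=\EE u$ and $\bar v=\EE v$. Substitute these expressions in \eqref{taylor} and take expectations. Using \eqref{mean} and \eqref{variance}, we find
\begin{equation}\label{system}
H_x\bar u-\theta_x\bar u^\perp-\beta\Theta\,\PP(\cF)\,e_x=O\bigl(L\eps+e^{-L}(|\bar u|+|\bar v|)\bigr).
\end{equation}
By \eqref{all} and Lemma~\ref{slide}, $\ps{e_x}{\bar u}=-2c_0\PP(\cF)+O(L\eps)$. Therefore
$$\beta\Theta\,\PP(\cF)=-\frac{\theta\Theta^2}{1+L}\ps{e_x}{\bar u}+O(\eps).$$
Up to $O(\eps)$, the left-hand side of \eqref{system} is thus the image of $\bar u$ under the symmetric operator
$$H_x-\theta_x(I-e_x\otimes e_x)+\frac{\theta\Theta^2}{1+L}\,e_x\otimes e_x.$$
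By \eqref{hess}, its eigenvalues are at least $\theta^3/(2L)$ when $L_0$ is large. Hence $|\bar u|\lesssim L^2\eps+Le^{-L}(|\bar u|+|\bar v|)$. The same bound holds for $\bar v$. Adding the two and absorbing the last term, we obtain the lemma.
\end{proof}

\subsection{Shortening the segment}

The factor $L^2$ in Lemma~\ref{crude} is harmless, because normal displacements decay exponentially towards the middle of the segment.

Let $c:=c_0$ if $|c_0|\le L/100$, and $c:=0$ otherwise. In the second case, Lemma~\ref{slide} gives $|c_0|\PP(\cF)\lesssim\eps$. So in both cases the random variable $a:=-2c\ind$ satisfies
\begin{equation}\label{a}
|\EE(\tau+a)|\lesssim\eps,\qquad\EE a^2\lesssim L\eps,\qquad|a|\le L/50.
\end{equation}
Consider the segment $s^*$ of length $L/2$ whose ends are $\sigma(t)$, for $t=c\pm L/4$. The ends of $gs^*$ are the points $\sigma'(t+a)$, and $d(\sigma(t),\sigma'(t+a))\le\Delta+|a|$ by convexity. Hence the quantity $\Delta^*$ associated with $s^*$ is at most $2(\Delta+|a|)$. By \eqref{variance} and \eqref{a},
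$$\EE\rho_{L/2}(\Delta^*)\lesssim\eps.$$

If $gs$ is near, matching $\sigma(t)$ with $\sigma'(t+a)$ is the minimal labelling of $gs^*$. By \eqref{inner}, the displacement of the end $\sigma(t)$ is then
$$(\tau+a)\,\dot\sigma(t)+J_t(u,v)+O\bigl(\rho_L(\Delta)+a^2/L\bigr).$$
This formula also holds if $gs$ is far, since the displacement and the first two terms are then $O(\Delta)$. By \eqref{a} and Lemma~\ref{crude}, its expectation is $O(\eps+\delta L^2\eps)=O(\eps)$.

Thus $\Lambda(s^*)\lesssim\eps$. Letting $\eps$ decrease to $\ell$ completes the proof of Theorem~\ref{main}.

\section{Growth of random Fibonacci sequences}\label{rec}

In this section $X$ is the upper half-plane, where
$$\sinh\frac{d(z,z')}2=\frac{|z-z'|}{2\sqrt{\im z\,\im z'}}\,.$$
The matrices $\left(\begin{smallmatrix}a&1\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}a&-1\\1&0\end{smallmatrix}\right)$ act by $z\mapsto a+1/\bar z$ and $z\mapsto a-1/z$, and $\ell=2\gamma$.

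\subsection{Midpoints and parabolic elements}

Fix a segment $s=(x,y)$, and write $\Delta(h)$ for the minimal value of $\Delta$ associated with an isometry $h$. Then $\Delta(h^{-1})=\Delta(h)$ and $\Delta(hh')\le\Delta(h)+\Delta(h')$.

\begin{lemma}\label{mid}
Let $z$ be the midpoint of $s$. Then $|\EE\exp_z^{-1}(gz)|\lesssim\Lambda(s)$. Moreover, if $h$ is parabolic and $r=d(z,hz)$, then
$$\sinh\frac{\Delta(h)}2\ge\cosh\frac L2\,\sinh\frac r2\qquad\text{and}\qquad\rho(r)\lesssim\rho_L(\Delta(h)).$$
\end{lemma}

\begin{proof}
By convexity, $d(z,gz)\le\Delta$. The vector $\exp_z^{-1}(gz)$ is a bounded linear function of $(u,v)$, up to an error $O(W+\rho_L(\Delta))$ if $s$ is long and $O(\rho(\Delta))$ if it is not. The first case follows from \eqref{inner} and \eqref{all}, and the second from Taylor's formula for the midpoint map. Taking expectations proves the first claim.

After conjugation, we may assume that $h$ is a horizontal translation. We have $d(x,hx)\le d(x,h^2x)\le d(x,hy)+d(y,hx)$. Hence $\Delta(h)\ge d(x,hx)$, and likewise $\Delta(h)\ge d(y,hy)$. The function $\zeta\mapsto\sinh(d(\zeta,h\zeta)/2)$ is proportional to $1/\im\zeta$, and $1/\im x+1/\im y=2\cosh(L/2)/\im z$. This gives the first inequality. It implies $\Delta(h)\ge r$ and, by concavity of $\arsinh$, $\Delta(h)\gtrsim(1+L)\min(1,r)$. The last inequality follows.
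\end{proof}

For a point $z$, a random point $z'$ and a real random variable $Y$, put
$$\Lambda_0(z,z'):=|\EE\exp_z^{-1}z'|+\EE\rho(d(z,z')),\qquad\cA(Y):=|\EE\log(1+iY)|.$$
Then $\Lambda((z,z))\asymp\Lambda_0(z,gz)$ and $\cA(Y)\asymp\EE\log(1+Y^2)+|\EE\arctan Y|$.

Suppose that $z'=z+2Y\im z$. Then $\rho(d(z,z'))\asymp\log(1+Y^2)$. Moreover, $\exp_z^{-1}z'$ is $2\arctan Y$ times the unit horizontal vector, up to an error $O(\log(1+Y^2))$. Hence
\begin{equation}\label{horizontal}
\Lambda_0(z,\,z+2Y\im z)\asymp\cA(Y).
\end{equation}
For $0<t\le2$ and real $b$, we have $\log(1+i(tY+b))=it\arctan Y+O(\log(1+Y^2)+|b|)$. Therefore
\begin{equation}\label{affine}
\cA(tY+b)\lesssim\cA(Y)+|b|.
\end{equation}

\subsection{Arbitrary random coefficients}

\begin{proof}[Proof of Theorem~\ref{coeff}]
In the Fibonacci case, $g(i)=i+a$. In the Anderson case, $g(e^{ik})=e^{ik}+a-2\cos k$. The upper bounds follow from Proposition~\ref{up} and \eqref{horizontal}, since $\cA(a/2)\asymp\cA(a)$ by \eqref{affine}.

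Conversely, let $\eps>\ell$ and choose $s$ with $\Lambda(s)\lesssim\eps$. Let $z=|z|e^{ik}$ be its midpoint, and put $w=\exp_z^{-1}(gz)$. If $g'$ is an independent copy of $g$, then $g^{-1}g'$ is parabolic or trivial. By Lemma~\ref{mid}, $|\EE w|\lesssim\eps$ and $\EE\rho(d(gz,g'z))\lesssim\eps$. The map $\exp_z^{-1}$ is $1$-Lipschitz, and $\rho$ is comparable to the convex function $\rho_0$. Jensen's inequality thus gives $\EE\rho(|w-\EE w|)\lesssim\eps$, and so
$$\Lambda_0(z,gz)\lesssim\eps.$$

The Busemann function $-\log\im$ satisfies \eqref{cos} with $|\xi|=1$, and its increment from $z$ to $gz$ is the constant $2\log|z|$. Taking expectations, we find $\log|z|=O(\eps)$. We can therefore move $gz$ vertically to the height of $z$, keeping $\Lambda_0\lesssim\eps$. By \eqref{horizontal},
$$\cA(Y)\lesssim\eps,\qquad\text{where}\quad Y:=\frac{a-c}{2|z|\sin k},\quad c:=(|z|\mp|z|^{-1})\cos k.$$
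The sign is $-$ in the Fibonacci case and $+$ in the Anderson case.

Let $\eps_0$ be a small absolute constant. If $\eps\ge\eps_0$, then
$$\cA(a/2)\lesssim1+\EE\log(1+Y^2)+\bigl|\log|z|\bigr|\lesssim\eps.$$
This settles both cases, the second one with wave number $\pi/2$.

Assume now that $\eps<\eps_0$, so that $1/2\le|z|\le2$. In the Fibonacci case $c=O(\eps)$, and \eqref{affine} gives $\cA(a/2)\lesssim\eps$. In the Anderson case, let $k'$ be the point of $[\eps,\pi-\eps]$ closest to $k$. Then $\sin k'\ge\sin k$, $\sin k'\gtrsim\eps$ and $c-2\cos k'=O(\eps^2)$. By \eqref{affine},
$$\cA\Bigl(\frac{a-2\cos k'}{2\sin k'}\Bigr)\lesssim\eps.$$
We conclude by letting $\eps$ decrease to $\ell$.
\end{proof}

\subsection{Biased signs: lower bounds}\label{signlow}

We turn to Theorem~\ref{signs}. The isometries are $g_+(z)=\lambda+1/\bar z$ and $g_-(z)=\lambda-1/z$. Their translation lengths are
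$$t_+:=2\arsinh(\lambda/2),\qquad t_-:=2\arcosh\max(1,\lambda/2).$$
For $p\ge1/2$, both expressions in the theorem are of order $t_+^2/(t_++q\log(2/q))$ on their respective ranges.

Let $s$ be any segment, with midpoint $z=|z|e^{ik}$. By Theorem~\ref{main}, it suffices to bound $\eps:=\Lambda(s)$ from below. Put $D:=\Delta(g_+)+\Delta(g_-)$ and $r_\pm:=d(z,g_\pm z)$. Then $t_\pm\le r_\pm\le D$. By \eqref{Lambda} and Lemma~\ref{mid},
\begin{equation}\label{two}
\min(p,q)\,\rho_L(D)\lesssim\eps,\qquad|pr_+-qr_-|\lesssim\eps.
\end{equation}
The isometry $h=g_+g_-^{-2}g_+$ is the translation by $2\lambda$. Both $h$ and $g_-^{-1}hg_-$ have $\Delta\le4D$, and one of the points $z$, $g_-z$ has imaginary part at most $\sin k$. Lemma~\ref{mid} gives
\begin{equation}\label{para}
\sinh2D\ge\frac{\lambda\cosh(L/2)}{\sin k},\qquad\rho_L(D)\gtrsim\log\Bigl(1+\frac{\lambda^2}{\sin^2k}\Bigr).
\end{equation}

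\begin{itemize}
\item {\bf Case $p\ge1/2$.} By \eqref{two}, either $\eps\gtrsim t_+$ and we are done, or $D\ge t_+/(4q)$. By \eqref{para}, $L\lesssim D+\log(2+D/\lambda)$. Hence
$$\eps\gtrsim q\rho_L(D)\gtrsim\frac{qD^2}{D+\log(2+D/\lambda)}\,.$$
The right-hand side increases with $D$, and $t_+\le\lambda$. So $\eps\gtrsim t_+^2/(t_++q\log(2/q))$.

\item {\bf Case $p\le1/2$, $\lambda\le1$.} Here \eqref{two} and \eqref{para} give $\eps\gtrsim p\lambda^2$ directly.

\item {\bf Case $p\le1/2$, $\lambda\ge1$.} By \eqref{para}, $D\gtrsim1+L$. Hence $pD\lesssim\eps$, and $t_-\le r_-\lesssim\eps$ by \eqref{two}. The logarithmic term of the theorem is $O(\sqrt p)$, so we may assume $\eps<\sqrt p$. We have $2|\log|z||\le r_-$ and $|\lambda-(|z|+|z|^{-1})\cos k|\le2\sinh(r_-/2)$. Consequently
$$\sin^2k\le2-2\cos k\lesssim|\lambda-2|+\sqrt p.$$
Now \eqref{two} and \eqref{para} give $\eps\gtrsim p\log\bigl(2+1/(p+|\lambda-2|)\bigr)$.
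\end{itemize}

\subsection{Biased signs: upper bounds}

By subadditivity, $\ell\le\EE\,d(z,gz)$ for every $z$. We take $z=e^{ik}$, for which $g_+z=z+\lambda$ and $g_-z=z+\lambda-2\cos k$. The choice $z=i$ gives $\ell\le t_+$. This is sufficient when $\lambda\ge3$. It is also sufficient when $p\ge1/2$ and $\lambda\gtrsim q\log(2/q)$. Three cases remain.

\smallskip
{\bf Case $p\le1/2$, $\lambda\le1/2$.} Choose $2\cos k=\lambda/q\le1$. The real random variable $gz-z$ is centered, with variance $O(p\lambda^2)$. By Proposition~\ref{up} and \eqref{horizontal}, $\ell\lesssim p\lambda^2$.

\smallskip
{\bf Case $p\le1/2$, $1/2\le\lambda\le3$.} For $\lambda\in[1/2,1]$, both expressions of the theorem are of order $p$, so we may use the second one throughout. We have
$$\ell\le\EE\,d(z,gz)\lesssim\frac{|\lambda-2\cos k|}{\sin k}+p\log\frac2{\sin k}\,.$$
If $\lambda\le2-p^2$, choose $2\cos k=\lambda$. The first term vanishes, and $\sin k\gtrsim p+|\lambda-2|$. Otherwise choose $k=p+\sqrt{\max(\lambda-2,0)}$. The first term is then $O(k)=O(p+t_-)$, and again $\sin k\gtrsim p+|\lambda-2|$. Either choice gives the required bound.

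\smallskip
{\bf Case $p\ge1/2$, $\lambda\le qL$, where $L:=\alpha\log(2/q)$.} Here $\alpha\le1$ is a small absolute constant, chosen below. We use a segment of length $L$.

Let $\sigma(t)=\tanh t+i/\cosh t$ be the unit semicircle, and let $n_b(z)=z+b$. We express tangent vectors at $\sigma(t)$ in the frame formed by $\dot\sigma(t)$ and the outward unit normal. The velocity of $b\mapsto n_b\sigma(t)$ at $b=0$ is then $(1,\sinh t)$. Write $g_\pm=n_\lambda j_\pm$. We have $j_\pm\sigma(t)=\sigma(\pm t)$, and both maps $j_\pm$ reverse the normal. Set
$$b:=\frac\lambda{2p},\qquad c:=\frac{\lambda(p-q)}{2pq},\qquad\text{so that}\quad b\le\lambda\le1,\quad 0\le c\le\frac{\lambda}{2q}\le\frac L2\,.$$
Let $s$ have ends $n_b\sigma(t)$, for $t=c\pm L/2$. We choose the labelling in which $g_-$ exchanges the ends and $g_+$ does not.

After conjugation by $n_b$, the end $\sigma(t)$ is matched with $n_{\lambda-b}\,j_+n_b\sigma(t)$ or with $n_{\lambda-b}\,j_-n_b\sigma(2c-t)$. For fixed $t$, regard these points as functions of $\lambda,b,c$. They stay within distance $O(1+L)$ of $i$, and the second derivatives of their displacement vectors are $O(e^{CL})$ for an absolute constant $C$. When $\lambda=b=0$, these vectors are exactly $0$ and $(-2c,0)$. Taylor's formula gives the displacements
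\begin{align*}
&\bigl(\lambda,\ (\lambda-2b)\sinh t\bigr)+O(\lambda^2e^{CL})&&\text{for }g_+,\\
&\bigl(\lambda-2b-2c,\ \lambda\sinh t\bigr)+O\bigl((\lambda^2+\lambda c)e^{CL}\bigr)&&\text{for }g_-.
\end{align*}
By the choice of $b$ and $c$, the main terms have mean zero. Since $qc\le\lambda$, we obtain, after increasing $C\ge1$,
$$\Lambda(s)\lesssim\lambda^2e^{CL}+\frac{qc^2}{1+L}\lesssim\lambda^2\Bigl(e^{CL}+\frac1{q(1+L)}\Bigr).$$
With $\alpha=1/(2C)$, the right-hand side is $O\bigl(\lambda^2/(q\log(2/q))\bigr)$. Proposition~\ref{up} completes the proof of Theorem~\ref{signs}.

\begin{remark}\label{points}
If $s$ has length $0$ and $p\ge1/2$, the first case of Section~\ref{signlow} gives $\Lambda(s)\gtrsim t_+^2/(t_++q)$. For $\lambda=q\to0$, this exceeds $\ell$ by a factor of order $\log(1/q)$. Segments are therefore needed in Theorem~\ref{main}, even for two Fibonacci matrices.
\end{remark}

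\section{Further developments and open questions}

\subsection{Size of the constants}
The constant in Theorem~\ref{main} is effective, but the proof makes it very large. The theorem gives orders of magnitude, and is of no use for locating a threshold such as the one computed in \cite{ET}. What are the best constants in Theorem~\ref{coeff}, and which laws approach them?

\subsection{Higher dimensions}
For $d\times d$ matrices, several length scales may coexist, and segments should presumably be replaced by polytopes in flats of the symmetric space. Lemma~\ref{energy} uses a kernel of negative type comparable to the distance, and property~(T) rules out such an invariant kernel when $d\ge3$. Is the difference between the extreme Lyapunov exponents still given, up to a factor depending only on $d$, by a finite-dimensional minimization involving one step?

\subsection{Dependent coefficients and the non-linear case}
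For Markov coefficients, one would attach a segment to each state, and the lengths would vary from step to step. We do not know the right form of \eqref{Lambda} in this setting. The non-linear recurrence $\widetilde F_{n+2}=|\lambda\widetilde F_{n+1}\pm\widetilde F_n|$ of \cite{JRR,JRR2} is not an i.i.d.\ matrix product, and our results do not cover it.

\end{document}
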